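\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{nthm}{Theorem}
\renewcommand{\thenthm}{\Alph{nthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{note}[theorem]{Note}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\Higgs}{Higgs}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}

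\begin{document}
\title{Nonabelian Hodge Theory For Dual Complexes Of Degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\pagestyle{plain}
\maketitle

\begin{abstract}
We prove that a semisimple local system on the dual complex of a projective degeneration, in any dimension and any characteristic, is the same thing as a unitary local system with a commuting Higgs cocycle. Hence the character varieties of the dual complex retract onto their compact forms, and a lattice in a semisimple Lie group can be its fundamental group only if it is virtually a product of free groups. For geometrically maximal degenerations over $\C$, cohomologically rigid local systems have finite monodromy. We also construct a degeneration of complex surfaces whose dual complex carries a Zariski dense local system that does not come from curves.
\end{abstract}

\section{Introduction}

\subsection{Main question}
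Let a smooth projective variety degenerate to a normal crossing variety with dual complex $\Delta$, and put $\Gamma=\pi_1(\Delta)$. For curves, $\Delta$ can be any connected graph \cite{Ba}. Soukhanov \cite{S} obtained the duncehat from a degeneration of surfaces which is \textbf{geometrically maximal}, meaning that all its strata are rational. He asked how far two-dimensional complexes can take over the role of graphs, and what constrains such constructions. So which complexes occur? As $\Delta$ has the homotopy type of the Berkovich space of the generic fiber, the same question for $\Gamma$ is the non-archimedean form of Serre's problem on fundamental groups of projective varieties.

We show that the representations of $\Gamma$ behave like those of a graph. A local system on a graph is given by one matrix on each edge, and the polar decomposition $\exp(A)U$ of that matrix can be shrunk to $U$. In higher dimension the triangles impose relations which usually forbid this. Our main result says that on a dual complex it is always possible, once the right frames are chosen.

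\subsection{Relation to earlier work}
The dual complex of a resolution of an isolated singularity can have any homotopy type \cite{KK,Ko}. For degenerations, Cartwright \cite{C} proved that the dual complex of a semistable family of surfaces is not homeomorphic to a surface of negative Euler characteristic, even with certain extra cells attached. He conjectured the same for homotopy equivalence. We use the same two geometric facts as he does: the triple point formula and the Hodge index theorem.

We combine them by summing a local inequality over the vertices. This is Garland's method \cite{G}, in the nonlinear form due to Wang \cite{W} and Izeki--Nayatani \cite{IN}. In those papers a strict inequality produces a fixed point. The Hodge index theorem gives exactly the borderline inequality, and our results come from the case of equality.

The statements are modeled on the theorems of Siu, Sampson, Corlette and Simpson for K\"ahler manifolds; see \cite{ABCKT,Si1}. The conclusions here are stronger: representations deform to unitary ones and not just to variations of Hodge structure, and only the sign of the real sectional curvature is used. Retractions of character varieties onto compact forms were found for free groups by Florentino and Lawton \cite{FL1}, who call groups with this property \emph{flawed} \cite{FL2}. Theorem D depends on the integrality theorem of Esnault and Groechenig \cite{EG}. In the example, the use of higher direct images follows Simpson \cite{Si2} and Katz \cite{K2}, and the use of small local exponents to force unitarity follows Deligne--Mostow \cite{DM} and Deroin--Tholozan \cite{DT}.

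\subsection{Purpose and organization of the paper}
All degenerations below are projective. Theorems A, B and C hold in every dimension and characteristic, including mixed characteristic. The paper has the following parts.

\medskip
\noindent\textbf{Notation} -- we fix the setting and prove the one intersection-theoretic identity that we need.

\medskip
\noindent\textbf{Harmonic maps} -- we prove that harmonic maps from $\Delta$ are flat on every simplex.

\begin{nthm}[Corollary \ref{cor:npc}]
Every map from $\Delta$ to a closed manifold $M$ of nonpositive curvature is homotopic to one that sends each simplex onto a flat totally geodesic simplex. If $\Delta$ is homotopy equivalent to $M$, then $M$ is flat. If the curvature is negative, the map factors up to homotopy through a graph.
\end{nthm}

For $\dim M=2$ this contains the projective, discretely valued case of Cartwright's conjecture.

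\medskip
\noindent\textbf{Higgs cocycles} -- we prove the main theorem.

\begin{nthm}[Theorem \ref{thm:main}, Corollary \ref{cor:path}]
Let $G$ be a real or complex reductive algebraic group with maximal compact subgroup $K$. The character variety of $\Gamma$ in $G$ is homeomorphic to the moduli space of Higgs pairs on $\Delta$. Scaling the Higgs cocycle is a strong deformation retraction of it onto $\Hom(\Gamma,K)/K$. Unitary representations are Zariski dense in the $\GL_r(\C)$-character variety.
\end{nthm}

\noindent\textbf{Properties of the dual complex} -- we derive the constraints.

\begin{nthm}[Theorem \ref{thm:props}, Corollary \ref{cor:lattice}]
Rigid semisimple local systems on $\Delta$ are unitary, and flat bundles on $\Delta$ have no real characteristic classes in positive degree. If $\Gamma$ is a lattice in a connected semisimple Lie group with trivial center and no compact factors, then $\Gamma$ is virtually a product of free groups.
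\end{nthm}

\begin{nthm}[Theorem \ref{thm:finite}]
For a geometrically maximal degeneration over $\C$, every irreducible cohomologically rigid local system on $\Delta$ with determinant of finite order has finite monodromy. If $\Gamma$ has property $(T)$, all its finite-dimensional complex representations have finite image.
\end{nthm}

In particular, the $2$-adic degeneration which defines Mumford's fake projective plane has no geometrically maximal counterpart over $\C$.

\medskip
\noindent\textbf{Example} -- Theorem D might suggest that over $\C$ everything comes from products of curves and from tori. We show that this is false.

\begin{nthm}[Theorem \ref{thm:example}]
There is a degeneration of complex surfaces with a representation $\Gamma\to\GL_6(\Z[e^{2\pi i/6}])$ which is Zariski dense in $\PGL_6(\C)$ and does not virtually factor through a product of free groups.
\end{nthm}

We know of no earlier example of this kind in residue characteristic zero.

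\medskip
\noindent\textbf{Questions} -- we list what remains open.

\section{Notation}

\subsection{Degenerations and dual complexes}

\begin{definition}
A \textbf{degeneration} of relative dimension $n\ge1$ is one of the following:
\begin{itemize}
\item a regular scheme $\cX$, flat and projective over a discrete valuation ring with algebraically closed residue field;
\item a complex manifold $\cX$ with a projective surjective morphism to a disk (a \textbf{complex} degeneration).
\end{itemize}
The central fiber $X=\sum m_vX_v$ is required to be connected, of pure dimension $n$, with simple normal crossing support.
\end{definition}

We fix a relatively ample divisor $H$. In the complex case we shrink the disk freely and write $X^\varepsilon$ for a nearby fiber.

The \textbf{dual complex} $\Delta$ has one $k$-simplex $\sigma$ for each connected component $X_\sigma$ of an intersection of $k+1$ distinct components of $X$. We write $\tilde\Delta$ for its universal cover. An oriented edge is written $e\colon u\to v$, and $\bar e$ is its reverse. Inside a given triangle with vertices $u,v,w$ we write $uv$ for the edge from $u$ to $v$. A local system on $\Delta$ is the same as a local system on $X$ which is constant on each component.

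\begin{note}\label{note:nc}
The families in \cite{S} have normal crossings without branch switching, but their components may self-intersect. Blowing up the strata in order of increasing dimension gives a degeneration in our sense and replaces $\Delta$ by its barycentric subdivision. So our results apply to projective families of this kind.
\end{note}

\begin{note}
Over a complete valuation ring, $\Delta$ is a deformation retract of the Berkovich space of the generic fiber; see \cite{N}. By resolution of singularities, Theorems A--C therefore apply to the Berkovich space of every connected smooth projective variety over $\C((t))$.
\end{note}

\subsection{Intersection numbers}
To an edge $e$ with ends $u,v$ and to a triangle $\tau$ with vertices $u,v,w$ we attach the positive numbers
\[
c_e=m_um_v\,(H^{n-1}\cdot X_e),\qquad c_\tau=m_um_vm_w\,(H^{n-2}\cdot X_\tau).
\]
Suppose that we are given a Euclidean space $E_v$ for each vertex $v$, and a vector $a_e\in E_v$ for each oriented edge $e$ leaving $v$, such that $|a_e|=|a_{\bar e}|$. Form the $E_v$-valued divisor
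\[
D_v=\sum_{e\colon v\to u}m_u\,a_e\otimes X_e\quad\text{on }X_v .
\]
Its square is defined using the scalar product of $E_v$. By the definition of $c_e$,
\begin{equation}\label{eq:degree}
m_v\,H^{n-1}\cdot D_v=\sum_{e\colon v\to u}c_e\,a_e .
\end{equation}

\begin{lemma}\label{lem:identity}
For $n\ge2$,
\[
\sum_v m_v\,H^{n-2}\cdot D_v^2=\sum_\tau c_\tau\sum_{u\in\tau}\bigl(|a_{vw}|^2-|a_{uv}-a_{uw}|^2\bigr),
\]
where in the inner sum $v,w$ are the two vertices of $\tau$ other than $u$.
\end{lemma}

\begin{proof}
Expand the left side. Two distinct divisors $X_e,X_{e'}$ on $X_u$ meet transversally along the strata of the triangles in which $e,e'$ form a corner. So the mixed terms contribute $2c_\tau\langle a_{uv},a_{uw}\rangle$ for each corner $u$ of each triangle $\tau$.

Let $e$ have ends $u,v$. The normal bundle of $X_e$ in $X_u$ is $\cO(X_v)|_{X_e}$, and symmetrically. So the two square terms belonging to $e$ add up to
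\[
m_um_v|a_e|^2\,H^{n-2}\cdot(m_uX_u+m_vX_v)\cdot X_e .
\]
Since $X$ is a principal divisor, this equals $-|a_e|^2\sum_{\tau\supset e}c_\tau$. This step is the triple point formula.

Thus $c_\tau$ appears with coefficient $2\sum_{u\in\tau}\langle a_{uv},a_{uw}\rangle-\sum_{e\subset\tau}|a_e|^2$. Expanding the right side gives the same coefficient.
\end{proof}

We also need the \textbf{Hodge index theorem} \cite{Kl}. Let $D$ be an $\R$-divisor on a smooth projective variety of dimension $n\ge2$ over an algebraically closed field, and let $H^{n-1}\cdot D=0$. Then $H^{n-2}\cdot D^2\le0$, with equality only if $D$ is numerically trivial. Taking orthonormal coordinates, we get the same statement for $E_v$-valued divisors.

\begin{note}\label{note:cover}
Attach to each simplex of a connected finite cover of $\Delta$ the stratum of its image. Then \eqref{eq:degree} and Lemma \ref{lem:identity} remain true. Sections \ref{sec:harm} and \ref{sec:higgs} use nothing else about $\cX$ besides the Hodge index theorem, so they apply to such covers as well.
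\end{note}

\section{Harmonic maps}\label{sec:harm}

Let $N$ be a Hadamard manifold, that is, a complete simply connected Riemannian manifold of nonpositive sectional curvature. We use three standard facts \cite[Part II]{BH}. The space $N$ is CAT(0). The inverse $\log_p\colon N\to T_pN$ of the exponential map is $1$-Lipschitz. The distance between two geodesics is a convex function of the parameter.

\begin{definition}
Let $\Gamma$ act on $N$ by isometries, and let $f$ be an equivariant map from the vertices of $\tilde\Delta$ to $N$. For $e\colon v\to u$ put $a_e=\log_{f(v)}f(u)$. The \textbf{energy} of $f$ is $\cE(f)=\sum c_e|a_e|^2$, summed over the unoriented edges of $\Delta$. The map $f$ is \textbf{harmonic} if $\sum_{e\colon v\to u}c_ea_e=0$ at every vertex $v$.
\end{definition}

Harmonic maps are the critical points of $\cE$. As $\cE$ is convex along geodesic variations, they are exactly its minima.

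A map from a simplex to $N$ is called \textbf{flat} if it is an affine map onto a Euclidean convex set, followed by a distance-preserving map. A flat map sends segments to geodesics of constant speed, so it is determined by the images of the vertices.

\begin{lemma}\label{lem:fill}
If $\exp_p$ preserves distances on a finite set $S\subset T_pN$, then it preserves distances on the convex hull of $S$.
\end{lemma}

\begin{proof}
Take $a,b\in S$ and $s\in[0,1]$, and put $c=(1-s)a+sb$. Let $q$ be the point with parameter $s$ on the geodesic from $\exp_pa$ to $\exp_pb$. Since $\log_p$ is $1$-Lipschitz,
\[
|\log_pq-a|\le s|a-b|,\qquad |\log_pq-b|\le(1-s)|a-b| .
\]
Hence $\log_pq=c$. For $x\in S$ the CAT(0) inequality gives $d(\exp_px,q)\le|x-c|$, and the Lipschitz property gives the opposite inequality. So $S\cup\{c\}$ satisfies the hypothesis again. Any two points of the convex hull can be adjoined in finitely many such steps.
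\end{proof}

\begin{theorem}\label{thm:flat}
Let $f$ be harmonic. Then every $D_v$ is numerically trivial on $X_v$, and $f$ extends to an equivariant map $\tilde\Delta\to N$ which is flat on each simplex.
\end{theorem}

\begin{proof}
By \eqref{eq:degree} we have $H^{n-1}\cdot D_v=0$. For $n=1$ there is nothing more to prove, so let $n\ge2$. Choose one lift of each vertex of $\Delta$, let $E_v$ be the tangent space at its image, and apply Lemma \ref{lem:identity}.

Every term on the left is $\le0$ by the Hodge index theorem. Every term on the right is $\ge0$, because
\[
|a_{vw}|=d(f(v),f(w))\ge|a_{uv}-a_{uw}| .
\]
So all terms vanish. On the left this says that $D_v$ is numerically trivial. On the right it says that, for any simplex $\sigma$ and any vertex $u$ of $\sigma$, the map $\exp_{f(u)}$ preserves distances on the set $\{0\}\cup\{a_{uv}:v\in\sigma,\ v\ne u\}$. Lemma \ref{lem:fill} gives a flat extension of $f$ over $\sigma$. By uniqueness, these extensions agree on common faces and are equivariant.
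\end{proof}

\begin{corollary}\label{cor:npc}
Let $M$ be a complete Riemannian manifold of nonpositive curvature and let $\varphi\colon\Delta\to M$ be continuous. Assume that $M$ is compact, or that $\varphi_*\Gamma$ fixes no point at infinity of $\tilde M$. Then $\varphi$ is homotopic to a map $F$ whose lift is flat on each simplex. Moreover:
\begin{enumerate}
\item if $M$ is closed and $\varphi_*\ne0$ on $H_{\dim M}(\,\cdot\,;\Z/2)$, then $M$ is flat;
\item if the curvature of $M$ is negative, then $F$ factors through a finite graph.
\end{enumerate}
\end{corollary}

\begin{proof}
Take a sequence $f_j$ minimizing the energy, and a base vertex $v_0$. For each vertex $x$ of $\tilde\Delta$ the distances $d(f_j(v_0),f_j(x))$ are bounded. So each element of $\Gamma$ moves the points $f_j(v_0)$ by a bounded amount.

If these points are unbounded, they accumulate at a fixed point at infinity. So in the second case they are bounded. If $M$ is compact, we make them bounded by translating $f_j$ by an element of $\pi_1(M)$ and conjugating $\varphi_*$ accordingly. By discreteness only finitely many conjugates of $\varphi_*$ occur, and we may assume there is only one. In both cases a subsequence converges to a harmonic map. Theorem \ref{thm:flat} gives $F$, and $F$ is homotopic to $\varphi$ because $M$ is aspherical.

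In case (1), $F$ is surjective. Up to a set of measure zero, $M$ is then covered by the interiors of flat simplices of full dimension. So its curvature vanishes.

In case (2), a flat simplex has an image of dimension at most $1$. So $F(\Delta)$ is a finite union of compact geodesic arcs. Two sufficiently short arcs meet in at most one point or in a common subarc. Hence this union is a finite graph.
\end{proof}

\section{Higgs cocycles}\label{sec:higgs}

\subsection{Setup}
Let $G\subset\GL_r(\C)$ be a real algebraic subgroup closed under conjugate transpose. Every real or complex reductive algebraic group has such a realization. Put $K=G\cap \mathrm U(r)$, and let $\mathfrak p$ be the space of Hermitian matrices in the Lie algebra of $G$, with $|A|^2=\tr A^2$.

Each element of $G$ is uniquely of the form $\exp(A)U$ with $A\in\mathfrak p$ and $U\in K$. The space $G/K$ is a Hadamard manifold. Its curvature vanishes on the plane spanned by $A,B\in\mathfrak p$ exactly when $[A,B]=0$.

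The \textbf{character variety} $\Char(\Gamma,G)$ is the space of semisimple representations $\Gamma\to G$ modulo conjugation by $G$, with the quotient topology. We use two facts from \cite{R,RS}: a semisimple representation has a closed conjugacy class, and $\Char(\Gamma,G)$ is Hausdorff.

A \textbf{cocycle} assigns $g_e\in G$ to each oriented edge, so that $g_{\bar e}=g_e^{-1}$ and $g_{uv}g_{vw}=g_{uw}$ on every triangle. A family $(x_v)$ of elements of $G$ acts by the gauge transformation $g_e\mapsto x_u^{-1}g_ex_v$ for $e\colon u\to v$. A spanning tree identifies the space of cocycles with the product of $\Hom(\Gamma,G)$ and a power of $G$. The first projection is the holonomy, and gauge orbits are the preimages of conjugacy classes.

Write $g_e=\exp(A_e)U_e$. Multiplying the $g_e$ along edge paths from the base vertex defines an equivariant map $f$ from the vertices of $\tilde\Delta$ to $G/K$, and frames in which $a_e=A_e$. Gauge transformations of $g$ produce all the other equivariant maps. We call $g$ \textbf{harmonic} if $f$ is, that is, if
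\begin{equation}\label{eq:harm}
\sum_{e\colon v\to u}c_eA_e=0\quad\text{for all }v .
\end{equation}
Equivalently, $g$ minimizes $\cE(g)=\sum c_e|A_e|^2$ in its gauge orbit. The function $\cE$ is proper on the space of cocycles.

\begin{definition}
A \textbf{Higgs pair} is a cocycle $U$ with values in $K$, together with elements $A_e\in\mathfrak p$ (the \textbf{Higgs cocycle}) such that:
\begin{enumerate}
\item $A_{\bar e}=-U_e^{-1}A_eU_e$, and $A_{uv}+U_{uv}A_{vw}U_{uv}^{-1}=A_{uw}$ on every triangle;
\item $[A_{uv},A_{uw}]=0$ at every corner of every triangle;
\item $\sum_{e\colon v\to u}m_uA_e\otimes X_e$ is numerically trivial on $X_v$ for every $v$.
\end{enumerate}
The space of Higgs pairs modulo gauge transformations with values in $K$ is denoted $\Higgs(\Delta,G)$.
\end{definition}

The definition does not involve $H$. If $(U,A)$ is a Higgs pair, so is $(U,sA)$ for every real $s$. By (1) and (2),
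\[
\exp(sA_{uv})U_{uv}\exp(sA_{vw})U_{vw}=\exp(sA_{uv})\exp(sA_{uw}-sA_{uv})U_{uw}=\exp(sA_{uw})U_{uw}.
\]
Hence
\begin{equation}\label{eq:scale}
g^s_e=\exp(sA_e)U_e
\end{equation}
is a cocycle in $\GL_r(\C)$ for every \emph{complex} $s$.

\subsection{The correspondence}

\begin{lemma}\label{lem:higgs}
The formula $g_e=\exp(A_e)U_e$ is a homeomorphism between Higgs pairs and harmonic cocycles.
\end{lemma}

\begin{proof}
A Higgs pair gives a cocycle by \eqref{eq:scale}. It is harmonic by (3) and \eqref{eq:degree}.

Conversely, let $g$ be harmonic. Theorem \ref{thm:flat} gives (3). It also shows that $A_{uv}$ and $A_{uw}$ are either proportional or span a plane of zero curvature, which gives (2). Therefore
\[
g_{vw}=g_{uv}^{-1}g_{uw}=\exp\bigl(U_{uv}^{-1}(A_{uw}-A_{uv})U_{uv}\bigr)\,U_{uv}^{-1}U_{uw}.
\]
Apply uniqueness of the polar decomposition to this identity and to $g_{\bar e}=g_e^{-1}$. It follows that $U$ is a cocycle and that (1) holds.
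\end{proof}

\begin{lemma}\label{lem:convex}
Let $g$ be harmonic and let $B_v$ be Hermitian matrices. For $e\colon u\to v$ put $g(s)_e=\exp(-sB_u)g_e\exp(sB_v)$. If $\cE(g(1))=\cE(g)$, or if $\cE(g(s))$ is bounded for $s\ge0$, then $B_ug_e=g_eB_v$ for all $e$.
\end{lemma}

\begin{proof}
By \eqref{eq:harm}, $g$ is also harmonic as a cocycle in $\GL_r(\C)$. So the function $s\mapsto\cE(g(s))$ is convex and has a minimum at $0$. Under either hypothesis it is constant on $[0,1]$. It is real analytic, so it is constant on $\R$. Hence $g(s)_e$ is bounded for $s\in\R$.

In eigenbases of $B_u$ and $B_v$ the entries of $g(s)_e$ are constant multiples of $e^{s(\beta'-\beta)}$, where $\beta,\beta'$ are the corresponding eigenvalues. So the entries with $\beta\ne\beta'$ vanish.
\end{proof}

\begin{theorem}\label{thm:main}
Taking the holonomy of $\exp(A)U$ defines a homeomorphism
\[
\Higgs(\Delta,G)\longrightarrow\Char(\Gamma,G).
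\]
\end{theorem}

\begin{proof}
By Lemma \ref{lem:higgs} we may work with harmonic cocycles.

\emph{The holonomy is semisimple.} Let $V_v\subset\C^r$ be subspaces with $g_eV_v=V_u$ for all $e\colon u\to v$. Let $B_v$ be the orthogonal projection onto $V_v$. The only nonconstant block of $g(s)_e$ maps $V_v^\perp$ to $V_u$, and it is proportional to $e^{-s}$. So the energy is bounded for $s\ge0$. By Lemma \ref{lem:convex}, the $V_v^\perp$ form a complementary local system.

\emph{Surjectivity.} A semisimple representation corresponds to a closed gauge orbit. The proper function $\cE$ attains its minimum on that orbit.

\emph{Injectivity.} Let $g$ and $g'$ be harmonic and related by the gauge transformation $x_v=\exp(B_v)k_v$, with $B_v\in\mathfrak p$ and $k_v\in K$. Then $\cE(g(1))=\cE(g')=\cE(g)$, so $g(1)=g$ by Lemma \ref{lem:convex}. Thus $g'$ is obtained from $g$ by the gauge transformation $(k_v)$.

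\emph{Continuity.} The map is clearly continuous. For the inverse, let $\rho_j\to\rho$ be semisimple representations and let $g_j$ be harmonic cocycles for $\rho_j$. The energy of $g_j$ is at most that of the cocycle obtained from $\rho_j$ and a spanning tree, so it is bounded. Hence every subsequence of $(g_j)$ has a limit point, which is harmonic. Its holonomy is conjugate to $\rho$, since $\Char(\Gamma,G)$ is Hausdorff. By injectivity, the classes of the $g_j$ converge to the class corresponding to $\rho$.
\end{proof}

\begin{corollary}\label{cor:path}
Every semisimple $\rho\colon\Gamma\to G$ is conjugate to the member $\rho_1$ of a family $\rho_s\colon\Gamma\to\GL_r(\C)$, holomorphic in $s\in\C$, with the following properties:
\begin{itemize}
\item for real $s$, $\rho_s$ is semisimple with values in $G$;
\item $\rho_0$ takes values in $K$;
\item for imaginary $s$, $\rho_s$ is unitary.
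\end{itemize}
The subspace $\Hom(\Gamma,K)/K$ is a strong deformation retract of $\Char(\Gamma,G)$. Unitary representations are Zariski dense in $\Char(\Gamma,\GL_r(\C))$.
\end{corollary}

\begin{proof}
Let $\rho_s$ be the holonomy of \eqref{eq:scale}. The retraction is $(U,A)\mapsto(U,sA)$ with $0\le s\le1$. If a regular function vanishes on unitary representations, then its value at $\rho_s$ is an entire function of $s$ vanishing on $i\R$. So it vanishes at $\rho_1$.
\end{proof}

\section{Properties of the dual complex}

\subsection{Arbitrary degenerations}
We use Weil's theorem \cite{We}: if $H^1(\Gamma,\mathrm{Ad}\,\rho)=0$, then all representations near $\rho$ are conjugate to $\rho$.

\begin{theorem}\label{thm:props}
Let $\Delta$ be the dual complex of a degeneration.
\begin{enumerate}
\item An isolated point of $\Char(\Gamma,G)$ is conjugate to a representation in $K$.
\item For any flat $G$-bundle on $\Delta$, all characteristic classes coming from $H^{>0}(BG,\R)$ vanish.
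\item Suppose that $H^1(\Gamma,V)=0$ for every finite-dimensional unitary representation $V$, as is the case when $\Gamma$ has property $(T)$. Then every representation $\Gamma\to\GL_r(\C)$ is conjugate to a unitary one.
\item If $\Gamma$ has a faithful semisimple representation in $\GL_r(\C)$, then $\Gamma$ embeds in $\mathrm U(r)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) The path $\rho_s$, $0\le s\le1$, passes through an isolated point of $\Char(\Gamma,G)$, so it is constant there.

(2) The cocycles form a real algebraic set, so its connected components are closed and path connected. On each of them $\cE$ has a minimum, which is a harmonic cocycle. The path \eqref{eq:scale} joins it to a cocycle in $K$. So, as a topological bundle, any flat $G$-bundle is induced from a flat $K$-bundle. Since $K$ is compact, all classes in $H^{>0}(BK,\R)$ are given by polynomials in the curvature, and they vanish on flat bundles.

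(3) Let $\rho$ be semisimple. Then $\End\rho_0$ is unitary, so $\rho_0$ is isolated by Weil's theorem and $\rho$ is conjugate to $\rho_0$. In general, this shows that the composition factors of $\rho$ are unitary. All extensions between them split by the hypothesis.

(4) For $\gamma\ne1$, the set of $s$ with $\rho_s(\gamma)=1$ is discrete in $\C$, as it does not contain $s=1$. Choose an imaginary $s$ outside the countable union of these sets.
\end{proof}

\begin{corollary}\label{cor:lattice}
If $\Gamma$ is isomorphic to a lattice in a connected semisimple Lie group with trivial center and no compact factors, then $\Gamma$ is virtually a product of free groups.
\end{corollary}

\begin{proof}
By Note \ref{note:cover} we may pass to a subgroup of finite index. So assume that $\Gamma=\Lambda_1\times\dots\times\Lambda_k$, where $\Lambda_i$ is a torsion-free irreducible lattice in a factor $G_i$ with Lie algebra $\mathfrak g_i$.

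Suppose that $G_i$ has real rank at least $2$. Let $\rho$ be the composition $\Gamma\to\Lambda_i\to\Aut(\mathfrak g_i)$, which is semisimple by the Borel density theorem. We have $H^1(\Lambda_i,\mathfrak g_i)=0$ by \cite[Ch.~IX]{Ma}. So for $\lambda\in\Lambda_i$ the function $\tr\rho_s(\lambda)$ is constant for real $s$ near $1$, and hence for all $s$. Thus the semisimple representations $\rho$ and $\rho_0$ are isomorphic. This makes $\Lambda_i$ bounded in $G_i$, which is absurd.

So $G_i$ has rank one, and $\Lambda_i$ is the fundamental group of a complete negatively curved manifold. It fixes no point at infinity. By Corollary \ref{cor:npc}(2), the projection $\Gamma\to\Lambda_i$ factors through a free group. This projection has a section, so $\Lambda_i$ is free.
\end{proof}

\begin{note}
Products of free groups do occur, for products of degenerating curves. The corollary excludes $\mathrm{SL}_k(\Z)$ for odd $k\ge3$, and Theorem \ref{thm:props}(3) excludes it for all $k\ge3$. Part (2) of the theorem excludes the mapping class group of genus $g\ge3$, whose symplectic representation has nonzero real first Chern class. Here we use that $H^2(\Gamma,\R)$ injects into $H^2(\Delta,\R)$.
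\end{note}

\subsection{Geometrically maximal degenerations}
A representation $\rho$ is \textbf{cohomologically rigid} if $H^1(\Gamma,\End^0\rho)=0$, where $\End^0$ denotes the endomorphisms of trace zero. We use the projective case of \cite[Theorem 1.1]{EG}: on a smooth connected complex projective variety, an irreducible cohomologically rigid local system with determinant of finite order is defined over the ring of integers of a number field.

\begin{theorem}\label{thm:finite}
Let $\cX$ be a projective family over a complex disk, with smooth total space. Assume that the central fiber $X$ is connected, reduced and normal crossing without branch switching. Assume also that $H^1(\hat X_v,\cO)=0$ for the normalization $\hat X_v$ of every component. These conditions hold for geometrically maximal degenerations.

Then every irreducible cohomologically rigid $\rho\colon\Gamma\to\GL_r(\C)$ with determinant of finite order has finite image. If $\Gamma$ has property $(T)$, then every representation $\Gamma\to\GL_r(\C)$ has finite image.
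\end{theorem}

\begin{proof}
By Note \ref{note:nc} we can use Corollary \ref{cor:path}. Formula \eqref{eq:scale} gives $\det\rho_s(\gamma)=e^{s\ell(\gamma)}\det\rho_0(\gamma)$ with $\ell(\gamma)$ real. Both $\det\rho_0$ and $\det\rho_1$ have modulus $1$, so $\ell=0$ and $\det\rho_s$ is constant. By Weil's theorem, the class of $\rho$ is isolated among classes with the same determinant. Hence $\rho\cong\rho_0$ is unitary. The hypotheses on $\rho$ are invariant under $\Aut(\C)$, so all Galois conjugates of $\rho$ are unitary too.

Put $W=\End^0\rho$. This unitary local system is isomorphic to its complex conjugate. Pull it back to $X$ and then to $\cX$, which retracts onto $X$. The sheaf $\cO_X$ has a resolution by the structure sheaves of the normalized strata $\hat X_\sigma$, twisted by the orientation spaces of the simplices; see \cite[\S2.5]{S}. Since $W$ is constant on each $\hat X_\sigma$, we obtain a spectral sequence
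\[
E_1^{p,q}=\bigoplus_{\dim\sigma=p}H^q(\hat X_\sigma,\cO)\otimes W_\sigma\ \Longrightarrow\ H^{p+q}(X,W\otimes\cO).
\]
The row $q=0$ is the cochain complex of $\Delta$ with coefficients in $W$. So $E_2^{1,0}=H^1(\Gamma,W)=0$. Also $E_1^{0,1}=0$ by assumption. Hence $H^1(X,W\otimes\cO)=0$, and by semicontinuity $H^1(X^\varepsilon,W\otimes\cO)=0$. The Hodge decomposition for unitary local systems now gives
\[
H^1(X^\varepsilon,W)=H^1(X^\varepsilon,W\otimes\cO)\oplus\overline{H^1(X^\varepsilon,\overline W\otimes\cO)}=0 .
\]

As $X$ is reduced, the family has a section, and so $\pi_1(X^\varepsilon)\to\pi_1(\cX)=\pi_1(X)\to\Gamma$ is surjective. Thus $\rho$ is irreducible and cohomologically rigid on $X^\varepsilon$. By \cite{EG}, its traces are integers in a fixed number field. All their conjugates have modulus at most $r$, so there are finitely many of them. By Burnside's theorem, an irreducible linear group with finitely many traces is finite.

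Finally, let $\Gamma$ have property $(T)$. By Theorem \ref{thm:props}(3), every representation is a sum of irreducible unitary ones. These are cohomologically rigid. Their determinants have finite order because $\Gamma$ has finite abelianization.
\end{proof}

\begin{note}
Mumford's fake projective plane \cite{Mu} has a model over $\Z_2$ whose central fiber is an irreducible rational normal crossing surface. There $\Gamma$ is a cocompact lattice in $\PGL_3(\mathbb Q_2)$, which is an infinite linear group with property $(T)$. So Theorem \ref{thm:finite} is false in mixed characteristic. Theorem \ref{thm:props} still applies, in agreement with the fact that Mumford's lattice comes from a definite unitary group.
\end{note}

\section{Example}

We build a local system on the space of pairs of points on a degenerating four-punctured sphere. Its monodromy is finite near each component of the central fiber and large globally.

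\subsection{Setup}
Put $\zeta=e^{2\pi i/6}$ and $\omega=\zeta^2$. For a nowhere vanishing holomorphic function $\phi$, let $\langle\phi\rangle$ be the local system of rank one spanned by the branches of $\phi^{1/6}$. We say that a monodromy eigenvalue $\zeta^k$ has \textbf{exponent} $k$.

On the space of pairs $(t,x)$ with $0<|t|<1$ and $x\in\C\setminus\{0,t,1\}$, consider
\begin{align*}
L_{\rm in}&=\langle x(x-t)^2\rangle\oplus\langle x^2(x-t)\rangle&&\text{for }|x|<1,\\
L_{\rm out}&=\langle x^3(1-x)\rangle\oplus\langle x^3(1-x)^2\rangle&&\text{for }|x|>|t| .
\end{align*}
On the overlap, the principal branches of $(1-t/x)^{1/6}$ and $(1-x)^{1/6}$ identify each of the four summands with $\langle x^3\rangle$. Glue $L_{\rm in}$ and $L_{\rm out}$ so that the summands of $L_{\rm out}$ are spanned by the columns of
\[
h=\begin{pmatrix}2&1\\1&1\end{pmatrix}.
\]
Call the result $L$. For $t\in(0,1)$ and a base point between $t$ and $1$, the monodromies of $L$ around $t$ and $1$ are $\diag(\zeta^2,\zeta)$ and $h\diag(\zeta,\zeta^2)h^{-1}$. They have no common eigenvector, so $L$ is irreducible on each fiber. Their product has determinant $1$ and trace $4\zeta^3-\zeta^4-\zeta^2=-3$. Its eigenvalues are $-\mu^{\pm1}$, where $\mu=(3+\sqrt5)/2$.

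Let $\cU$ be the space of triples $(t,z_1,z_2)$ with $0<|t|<1$ and with distinct $z_1,z_2\in\C\setminus\{0,t,1\}$. Let $\cU_t$ be its fiber over $t$. Put $S=\{0,t,1,\infty,z_1,z_2\}$, and let $j$ be the inclusion of $\mathbb P^1\setminus S$ in $\mathbb P^1$. Define
\[
W=L\otimes\Bigl\langle\frac{(x-z_1)(x-z_2)}{x(x-1)}\Bigr\rangle,\qquad V=H^1(\mathbb P^1,j_*W).
\]
The exponents of $W$ are $(0,1)$ at $0$ and at $1$, they are $(2,1)$ at $t$ and at $\infty$, and they are $(1,1)$ at $z_1$ and at $z_2$. So $V$ is a local system on $\cU$ of rank $(1+1+2+2+2+2)-4=6$. Like $W$, it is defined over $\Z[\zeta]$.

\subsection{Local monodromy}
For each of the four sets $I$ with $\{0,t\}\subset I\subset\{0,t,z_1,z_2\}$, let $\cU_I\subset\cU$ be the open set where $|a|<|b|$ for all $a\in I$ and $b\in S\setminus I$.

\begin{lemma}\label{lem:tube}
On each connected component of $\cU_I$, the monodromy of $V$ is finite.
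\end{lemma}

\begin{proof}
Put $k=|I|-2\in\{0,1,2\}$. Over $\cU_I$, a continuously varying circle $|x|=R$ with $|t|<R<1$ separates $I$ from its complement. The monodromy of $W$ along it is the scalar $\zeta^{k+2}\ne1$, so the circle has no cohomology. By Mayer--Vietoris, $V$ is the sum of the cohomologies of the two disks. On each disk $W$ is a sum of two local systems of rank one. So $V$ splits over $\cU_I$ into four summands.

Regard the boundary of each disk as one more puncture. Each summand is then $H^1(\mathbb P^1,j_*\,\cdot\,)$ of a rank one system, with the following exponents:
\[
\begin{array}{c|ccc}
&\text{fixed points}&\text{points }z_i&\text{boundary}\\\hline
\text{inner disk}&(0,2)\text{ or }(1,1)&1,\ \ k\text{ times}&4-k\\
\text{outer disk}&(0,2)\text{ or }(1,1)&1,\ \ 2-k\text{ times}&k+2
\end{array}
\]
In all four cases the exponents add up to $6$.

By \cite[Corollary 2.21]{DM}, if a rank one system has nontrivial local monodromies $e^{2\pi i\alpha_l}$ with $0<\alpha_l<1$, then the Hermitian intersection form on this cohomology group has signature $(\sum\alpha_l-1,\sum(1-\alpha_l)-1)$. In our case $\sum\alpha_l=1$, so the form is definite. The monodromy preserves both this form and a $\Z[\zeta]$-lattice. Hence it is finite.
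\end{proof}

\subsection{Global monodromy}
Fix $t\in(0,1)$.

\begin{lemma}\label{lem:torus}
There are commuting elements $a,b\in\pi_1(\cU_t)$ whose monodromies generate a subgroup $\Z^2\subset\PGL_6(\C)$.
\end{lemma}

\begin{proof}
Take two adjacent concentric annuli $R_1,R_2$ which surround the segment $[t,1]$ and do not surround $0$. Let $z_i$ run along the core of $R_i$. This defines a torus in $\cU_t$. Let $a$ and $b$ be the loops in which only $z_1$, respectively only $z_2$, moves.

The three boundary circles cut the sphere into $R_1$, $R_2$ and two disks. Along these circles $W$ has eigenvalues of modulus $\mu^{\pm1}$, so they have no cohomology. Over the torus, $V$ is therefore the sum of the contributions of the four pieces. Each annulus contributes rank $2$, and so the disks together contribute rank $2$.

On a piece which does not contain $z_1$, the loop $a$ only multiplies $(x-z_1)^{1/6}$ by a root of unity. So $a$ acts on its cohomology by that scalar. For the piece $R_1$, rotation of the annulus identifies the family of punctured annuli over $a$ with $S^1\times(R_1\setminus\mathrm{pt})$. On this product $W$ is a sum of two rank one systems, whose monodromies along $S^1$ have moduli $\mu$ and $\mu^{-1}$. These monodromies are the eigenvalues of $a$ on the contribution of $R_1$.

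The same holds for $b$ and $R_2$. So the eigenvalues of $a^pb^q$ have moduli $1,1,\mu^{\pm p},\mu^{\pm q}$. This element is scalar only if $p=q=0$.
\end{proof}

\begin{lemma}\label{lem:dense}
The monodromy group of $V$ on $\cU_t$ is Zariski dense in $\PGL_6(\C)$.
\end{lemma}

\begin{proof}
Fix $z_1$ and let $z_2$ vary. Then $V$ is Katz's middle convolution $\mathrm{MC}_\zeta(F)$ of the irreducible rank two system $F=L\otimes\langle(x-z_1)/(x(x-1))\rangle$. We use two properties of this operation; see \cite{K2} and \cite[\S2]{DR}.
\begin{itemize}
\item $\mathrm{MC}_\zeta(F)$ is irreducible.
\item Suppose that the local monodromy of $F$ at a finite point is semisimple and does not have the eigenvalue $\zeta^{-1}$. Then that of $\mathrm{MC}_\zeta(F)$ is semisimple, and its eigenvalues other than $1$ are the numbers $\zeta\alpha$, for the eigenvalues $\alpha\ne1$ of $F$.
\end{itemize}
So the monodromy group on the $z_2$-line is irreducible and is generated by semisimple elements $B_0,B_1,B_t,B_{z_1}$ whose eigenvalues other than $1$ are
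\[
(\omega),\qquad(\omega),\qquad(-1,\omega),\qquad(\omega,\omega).
\]

This group is primitive. Indeed, suppose that it permutes the summands of a nontrivial decomposition of $V$. It does so transitively. An element of order $3$ which moves a summand has the eigenvalue $\omega^2$. So $B_0$, $B_1$, $B_t^4$ and $B_{z_1}$ preserve every summand. The remaining generator $B_t^3$ is a reflection of order $2$, and it can only exchange one pair of summands of dimension $1$. This contradicts transitivity.

Let $\mathbf G\subset\GL_6(\C)$ be the Zariski closure of the monodromy group on $\cU_t$. It is irreducible and primitive, so $V$ is isotypic for $\mathbf G^\circ$. Thus $V=V'\otimes V''$, where $V'$ is irreducible for $\mathbf G^\circ$, and each element of $\mathbf G$ is a tensor product of two operators. The element $B_0$ has exactly one eigenvalue different from $1$, so one of the two factors has dimension $1$. It is not $V'$, since $\mathbf G$ is infinite modulo scalars by Lemma \ref{lem:torus}.

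Hence the derived Lie algebra of $\mathbf G$ is semisimple and irreducible. It is normalized by the pseudo-reflection $B_0$, whose determinant is not $\pm1$. By \cite[Theorem 1.4]{K1}, a Lie algebra with these properties is $\mathfrak{sl}(V)$.
\end{proof}

\subsection{The degeneration}

\begin{theorem}\label{thm:example}
There is a complex degeneration of surfaces and a representation $\rho\colon\Gamma\to\GL_6(\Z[\zeta])$ whose projectivization $\bar\rho\colon\Gamma\to\PGL_6(\C)$ has Zariski dense image, with the following property. If $\Gamma'\subset\Gamma$ has finite index, then no homomorphism from $\Gamma'$ to a finite product of free groups has kernel contained in $\ker\bar\rho$.
\end{theorem}

\begin{proof}
Let $\overline\cU$ be the preimage of the disk $|t|<1$ under the forgetful map $\overline M_{0,6}\to\overline M_{0,4}$. It is smooth, projective over the disk, and contains $\cU$ as the complement of a divisor. Its central fiber is the union of four divisors $D_I$, where $D_I$ parametrizes curves with a node separating $I$ from $S\setminus I$.

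For $a\in I\setminus\{0\}$ and $b\in S\setminus(I\cup\{\infty\})$, the ratio $a/b$ is a cross-ratio. It extends to a morphism $\overline M_{0,6}\to\mathbb P^1$ which vanishes on $D_I$. Hence $\cU_I=\cU\cap\mathcal N_I$ for an open neighborhood $\mathcal N_I$ of $D_I$. After shrinking the disk, the four sets $\mathcal N_I$ cover $\overline\cU$.

Let $\cU'\to\cU$ be the connected finite cover given by the kernel of the monodromy of $V$ modulo $3$. By Minkowski's lemma, the monodromy group of $V$ on $\cU'$ is torsion-free. Extend $\cU'$ to a normal finite cover of $\overline\cU$. Resolve its singularities, without changing $\cU'$, so that the central fiber has simple normal crossing support. Replace the disk by the Stein factorization. We obtain a complex degeneration of surfaces $\cY\supset\cU'$ with central fiber $Y$.

Let $\cY_I$ be the preimage of $\mathcal N_I$. On each component of $\cY_I\cap\cU'$ the monodromy of $V$ is torsion-free, and it is finite by Lemma \ref{lem:tube}. So it is trivial. Therefore $V$ extends to a local system on $\cY$ which is constant on each component of each $\cY_I$. Every irreducible component of $Y$ maps into some $D_I$, and so lies in some $\cY_I$. Hence $V|_Y$ comes from a representation $\rho\colon\Gamma\to\GL_6(\Z[\zeta])$.

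For small $t>0$, a subgroup of finite index in $\pi_1(\cU_t)$ maps to $\pi_1(\cY)=\pi_1(Y)$ and then to $\Gamma$, compatibly with $V$. So $\bar\rho(\Gamma')$ is Zariski dense by Lemma \ref{lem:dense}. By Lemma \ref{lem:torus}, $\Gamma'$ contains two commuting elements whose images under $\bar\rho$ generate $\Z^2$.

Suppose that $\Gamma'\to F_1\times\dots\times F_k$ has kernel contained in $\ker\bar\rho$, with all $F_i$ free. Let $N_i$ be the kernel of $\Gamma'\to F_i$. The Zariski closure of $\bar\rho(N_i)$ is normal in $\PGL_6(\C)$, so it is either trivial or the whole group. If it were the whole group for every $i$, then
\[
[N_1,[N_2,\dots[N_{k-1},N_k]\dots]]\subset N_1\cap\dots\cap N_k\subset\ker\bar\rho
\]
would have dense image, which is impossible. So $\bar\rho|_{\Gamma'}$ factors through some $\Gamma'/N_i$, which is a free group. But commuting elements of a free group generate a cyclic group. This is a contradiction.
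\end{proof}

\section{Questions}

Our results constrain dual complexes but do not classify them. They say nothing when $\Delta$ is simply connected, and in particular they do not address Soukhanov's conjecture that his surface deforms to Barlow's.

The proof of Theorem \ref{thm:finite} needs the components to be regular in order to pass from $\Delta$ to the nearby fiber. We do not know whether the last assertion of that theorem needs this.

\begin{question}
Can the dual complex of a complex degeneration have a fundamental group with property $(T)$ which has an infinite linear quotient over $\C$?
\end{question}

Geometrically maximal degenerations of surfaces with $h^{1,0}=h^{2,0}=0$ have rationally acyclic dual complexes \cite{S}. Spines of homology $3$-spheres are natural candidates, and the duncehat is a spine of $S^3$. Corollary \ref{cor:npc} excludes spines of hyperbolic homology spheres, but it leaves the Poincar\'e sphere open.

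\begin{question}
Is some dual complex of a degeneration of surfaces acyclic over $\Z$ but not contractible?
\end{question}

The exponents in our example leave room for only a few moving points.

\begin{question}
Is there, in every relative dimension $n$, a complex degeneration and a Zariski dense representation of $\Gamma$ in a simple adjoint group, with discrete image, which is injective on a subgroup $\Z^n\subset\Gamma$?
\end{question}

\begin{thebibliography}{ABCKT}

\bibitem[ABCKT]{ABCKT} J. Amor\'os, M. Burger, K. Corlette, D. Kotschick, D. Toledo, \textsl{Fundamental groups of compact K\"ahler manifolds}, Math. Surveys Monogr. 44, AMS, 1996.
\bibitem[Ba]{Ba} M. Baker, \textsl{Specialization of linear systems from curves to graphs}, with an appendix by B. Conrad, Algebra Number Theory 2 (2008), 613--653.
\bibitem[BH]{BH} M. Bridson, A. Haefliger, \textsl{Metric spaces of non-positive curvature}, Springer, 1999.
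\bibitem[C]{C} D. Cartwright, \textsl{Excluded homeomorphism types for dual complexes of surfaces}, arXiv:1506.04712.
\bibitem[DM]{DM} P. Deligne, G. D. Mostow, \textsl{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES 63 (1986), 5--89.
\bibitem[DR]{DR} M. Dettweiler, S. Reiter, \textsl{Painlev\'e equations and the middle convolution}, arXiv:math/0605384.
\bibitem[DT]{DT} B. Deroin, N. Tholozan, \textsl{Supra-maximal representations from fundamental groups of punctured spheres to $\mathrm{PSL}(2,\R)$}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).
\bibitem[EG]{EG} H. Esnault, M. Groechenig, \textsl{Cohomologically rigid local systems and integrality}, Selecta Math. 24 (2018), 4279--4292.
\bibitem[FL1]{FL1} C. Florentino, S. Lawton, \textsl{The topology of moduli spaces of free group representations}, Math. Ann. 345 (2009), 453--489.
\bibitem[FL2]{FL2} C. Florentino, S. Lawton, \textsl{Flawed groups and the topology of character varieties}, arXiv:2012.08481.
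\bibitem[G]{G} H. Garland, \textsl{$p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups}, Ann. of Math. 97 (1973), 375--423.
\bibitem[IN]{IN} H. Izeki, S. Nayatani, \textsl{Combinatorial harmonic maps and discrete-group actions on Hadamard spaces}, Geom. Dedicata 114 (2005), 147--188.
\bibitem[K1]{K1} N. Katz, \textsl{Exponential sums and differential equations}, Ann. of Math. Stud. 124, Princeton, 1990.
\bibitem[K2]{K2} N. Katz, \textsl{Rigid local systems}, Ann. of Math. Stud. 139, Princeton, 1996.
\bibitem[KK]{KK} M. Kapovich, J. Koll\'ar, \textsl{Fundamental groups of links of isolated singularities}, J. Amer. Math. Soc. 27 (2014), 929--952.
\bibitem[Kl]{Kl} S. Kleiman, \textsl{Les th\'eor\`emes de finitude pour le foncteur de Picard}, SGA 6, Expos\'e XIII, Lecture Notes in Math. 225, Springer, 1971.
\bibitem[Ko]{Ko} J. Koll\'ar, \textsl{Links of complex analytic singularities}, arXiv:1209.1754.
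\bibitem[Ma]{Ma} G. A. Margulis, \textsl{Discrete subgroups of semisimple Lie groups}, Springer, 1991.
\bibitem[Mu]{Mu} D. Mumford, \textsl{An algebraic surface with $K$ ample, $(K^2)=9$, $p_g=q=0$}, Amer. J. Math. 101 (1979), 233--244.
\bibitem[N]{N} J. Nicaise, \textsl{Berkovich skeleta and birational geometry}, arXiv:1409.5229.
\bibitem[R]{R} R. W. Richardson, \textsl{Conjugacy classes of $n$-tuples in Lie algebras and algebraic groups}, Duke Math. J. 57 (1988), 1--35.
\bibitem[RS]{RS} R. W. Richardson, P. Slodowy, \textsl{Minimum vectors for real reductive algebraic groups}, J. London Math. Soc. 42 (1990), 409--429.
\bibitem[S]{S} L. Soukhanov, \textsl{A surface degeneration with non-collapsible contractible dual complex}, arXiv:2012.10995.
\bibitem[Si1]{Si1} C. Simpson, \textsl{Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992), 5--95.
\bibitem[Si2]{Si2} C. Simpson, \textsl{Some families of local systems over smooth projective varieties}, Ann. of Math. 138 (1993), 337--425.
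\bibitem[W]{W} M.-T. Wang, \textsl{A fixed point theorem of discrete group actions on Riemannian manifolds}, J. Differential Geom. 50 (1998), 249--267.
\bibitem[We]{We} A. Weil, \textsl{Remarks on the cohomology of groups}, Ann. of Math. 80 (1964), 149--157.

\end{thebibliography}
\end{document}
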